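\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\renewcommand{\H}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

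\title{Almost-fuchsian structures on vector bundles in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a closed arithmetic hyperbolic manifold of simplest type, and let $\xi$ be an oriented vector bundle over a closed oriented manifold, whose total space has the dimension of $X$. We show that the pull-back of $\xi$ by some map of positive degree covers $X$, with a zero section that is minimal and has arbitrarily small second fundamental form. Almost-fuchsian submanifolds therefore realize, up to a positive factor, all normal characteristic numbers, in every dimension and codimension. This gives almost-fuchsian $\R^n$-bundles of nonzero Euler number over closed $n$-manifolds for every even $n$, and almost-fuchsian disc bundles over closed $4$-manifolds of nonzero signature.
\end{abstract}
\maketitle
\tableofcontents

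\section{Introduction}
\subsection{Context}

\subsubsection{Hyperbolic structures on vector bundles}
This paper is about closed minimal submanifolds of hyperbolic manifolds which are almost totally geodesic and yet have twisted normal bundles. We prove that they exist in every dimension and codimension, and that any twisting can be achieved.

The normal bundle of a totally geodesic submanifold of a hyperbolic manifold is flat and orthogonal, so its rational characteristic classes vanish. Gromov--Lawson--Thurston \cite{GLT88} and Kuiper \cite{Kui88} discovered that nontrivial disc bundles over surfaces can nevertheless be hyperbolic. Martelli--Riolo--Slavich \cite{MRS20} found such a bundle covering a closed hyperbolic $4$-manifold. Examples over $3$-manifolds are recalled in \cite[\S2]{Bel98}. Over a fixed closed hyperbolic manifold of dimension at least $3$, only finitely many vector bundles of a given rank are hyperbolic, by work of Kapovich and Belegradek (see \cite{Kap07}). A general existence theorem must therefore allow the base to change.

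\subsubsection{Almost-fuchsian submanifolds}
For $0<\eps<1$, we call an immersion of a closed manifold into a hyperbolic manifold \emph{$\eps$-almost-fuchsian} if it is minimal and $|\II(u,u)|\le\eps|u|^2$ for all tangent vectors $u$. The notion goes back to Uhlenbeck \cite{Uhl83}. Such an immersion determines a convex-cocompact hyperbolic structure on the total space of its normal bundle.

Bronstein \cite{Bro23} showed that $\eps$-almost-fuchsian surfaces in dimension $4$ can have nontrivial normal bundle, however small $\eps$ is. The corresponding representations cannot be deformed to fuchsian ones. See \cite{Bro24} for a complex hyperbolic version. The proof solves the Gauss and Ricci equations, which over a Riemann surface form a determined elliptic system. In higher dimension these equations are overdetermined. We know of no earlier almost-fuchsian example with a nonzero rational Euler or Pontryagin class in its normal bundle over a base of dimension at least $3$.

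\subsubsection{Nearly geodesic submanifolds of closed manifolds}
Kahn--Markovic \cite{KM12} proved that every closed hyperbolic $3$-manifold contains nearly geodesic closed surfaces. Han--Jiang \cite{HJ26} studied asymptotically geodesic hypersurfaces, and constructed them in arithmetic manifolds of simplest type. In these results the normal bundle has rank one and carries no rational invariant.

\subsubsection{Hyperbolization}
The intrinsic version of our question is whether nearly constant negative curvature restricts characteristic numbers. Ontaneda \cite{Ont20} showed that it does not, by smoothing the strict hyperbolization of Charney--Davis \cite{CD95}. See \cite{LR22,BRR26} for recent work on that construction. Its pieces are right-angled, and are cut out of arithmetic manifolds. Gluing them creates cone angles that differ from $2\pi$ by multiples of $\pi/2$. Such a defect can be spread out in an abstract metric, but it is far too large for a nearly geodesic immersion. Our main task is to glue arithmetic pieces with arbitrary rational shapes, so that all bending angles can be small.

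\subsection{Statement of the results}

\begin{theorem}\label{main}
Let $n\ge2$ and $k\ge1$, and let $X$ be a closed arithmetic hyperbolic manifold of simplest type and of dimension $m=n+k$. Let $M$ be a closed connected oriented smooth $n$-manifold, $\xi$ an oriented vector bundle of rank $k$ over $M$, and $\eps\in(0,1)$. There are a closed connected oriented $n$-manifold $M'$, a map $f:M'\to M$ of positive degree and an immersion $\psi:M'\to X$ such that:
\begin{itemize}
\item[(a)] $\psi$ is minimal and $|\II(u,u)|\le\eps|u|^2$ everywhere.
\item[(b)] The normal bundle of $\psi$ is isomorphic to $f^*\xi$.
\item[(c)] $\psi$ is injective on $\pi_1$, with convex-cocompact image. The associated cover of $X$ is diffeomorphic to the total space of $f^*\xi$, with $M'$ as zero section.
\item[(d)] $\psi$ lifts to an embedding in a finite cover of $X$.
\end{itemize}
\end{theorem}

There is no hypothesis on the topology of $M$ or $\xi$. Manifolds $X$ as in the theorem exist in every dimension, and in even dimension every arithmetic hyperbolic manifold is of simplest type.

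\begin{corollary}\label{coreuler}
Let $n\ge2$ be even and $\eps\in(0,1)$. Every closed arithmetic hyperbolic $2n$-manifold is covered by an $\R^n$-bundle of nonzero Euler number over a closed $n$-manifold, with $\eps$-almost-fuchsian zero section.
\end{corollary}

\begin{corollary}\label{cordisc}
Let $n\ge2$ be even and $\eps\in(0,1)$. Every closed arithmetic hyperbolic $(n+2)$-manifold is covered by an open disc bundle over a closed $n$-manifold, with $\eps$-almost-fuchsian zero section, whose Euler class satisfies $e^{n/2}\ne0$ rationally. For $n=4$ the base has nonzero signature.
\end{corollary}

\begin{corollary}\label{corbord}
Let $X$ be as in Theorem \ref{main}, with $m\ge2n-1$, and let $\eps\in(0,1)$. The $\eps$-almost-fuchsian $n$-manifolds in $X$ span the rational oriented cobordism group in dimension $n$. Their limit sets are $(n-1)$-spheres of Hausdorff dimension at most $(n-1)\sqrt{(1+2\eps^2)/(1-\eps^2)}$.
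\end{corollary}

By the Gauss equation, the metric induced on $M'$ has curvature in $[-1-2\eps^2,-1+\eps^2]$. So Corollary \ref{corbord} contains Ontaneda's theorem that arbitrarily pinched closed manifolds can have nonzero Pontryagin numbers. Our proof does not use that theorem.

\begin{remark}
We do not control the degree of $f$. For $n=k=2$ we thus do not recover the Euler number $1$, nor the superminimality, of the surfaces of \cite{Bro23}.
\end{remark}

\subsection{Scheme of proof}

\subsubsection{Writing the gluing equations}
We reduce to the case where $M$ is immersed in $\R^m$ with normal bundle $\xi$, and we approximate it by a polyhedron with small bending angles. We then look for a piecewise totally geodesic manifold in $X$ with the same cones at its vertices. A piece of this manifold has a corner in every chamber of a hyperplane arrangement, so the numbers of vertices of the various types must satisfy linear equations. As in \cite{KM12} and \cite{Ago13}, we solve the linear equations first. The Brianchon--Gram relation gives a solution, but with signs. Its negative terms are cones containing a line, which are simpler, and they will be cancelled by induction. This is Section \ref{seccones}.

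\subsubsection{Building the pieces}
In Section \ref{secpieces} we cut a finite cover of $X$ along totally geodesic hypersurfaces through a point. This is the idea of Charney--Davis, applied to an arbitrary rational arrangement. The key result is Proposition \ref{filling}: a finite cover of the boundary of a piece, subject only to a condition on degrees, bounds a cover of the piece in a stable sense. It follows from a theorem of Wilton--Zalesskii and from Burnside's theory of marks.

\subsubsection{Assembling the manifold}
In Section \ref{secglue} we glue the pieces in order of increasing dimension. The extra boundary required by stable filling is taken from closed manifolds with simpler vertices, which exist by the same induction. The result is a hyperbolic analogue of Gaifullin's construction of combinatorial manifolds with prescribed links \cite{Gai08}.

\subsubsection{Making it minimal}
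At unit scale, the resulting manifold is a graph of small slope. In Section \ref{secmin} we smooth it and perturb it to a minimal immersion. Section \ref{secproof} computes the degree and the normal bundle.

\section{Polyhedral cones and the gluing equations}\label{seccones}

Throughout, $C$ and $O(\cdot)$ involve constants that depend only on $m$.

\subsection{The arithmetic setting}
Write $X=\Gamma\backslash\H^m$. By definition, $\Gamma$ is commensurable with $\SO(q,\mathcal O_\kk)$. Here $\kk\subset\R$ is a totally real number field, and $q$ is an anisotropic quadratic form over $\kk$, of signature $(m,1)$, whose other Galois conjugates are definite. We may replace $X$ by a finite cover. So we assume that $\Gamma\subset\SO_0(q,\mathcal O_\kk)$ and that $X$ has injectivity radius greater than $10$.

\begin{theorem}[\cite{BHW11,HW12}, with \cite{Hag08}]\label{sep}
Every convex-cocompact subgroup of $\Gamma$ is separable in $\Gamma$, and is virtually the fundamental group of a compact special cube complex.
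\end{theorem}

The word \emph{rational} means defined over $\kk$. Fix a point $o\in\H^m\subset\R^{m,1}$ on a rational line, and let $E=o^\perp$. This is a Euclidean space in which rational points are dense. For a cone $A\subset E$ we put
\[
H_A=\H^m\cap(\R o+A).
\]
In the Klein model centred at $o$, this is the intersection of $A$ with the unit ball.

For a rational subspace $P\subset E$, let $\Gamma_P\subset\Gamma$ be the pointwise stabilizer of $P^\perp\subset E$. It is an arithmetic group of an anisotropic form, so it acts cocompactly on $H_P$. It preserves $H_A$ whenever $A+P=A$.

\subsection{Labelled cones}
Until Section \ref{secproof}, we fix a closed connected oriented $n$-manifold $M$, an immersion $\iota:M\to E$, and a number $\delta>0$ which is small in terms of $m$. Let $\Pi_y$ be the oriented plane $d\iota(T_yM)$. Choose a smooth triangulation $\cK$ of $M$ such that $\Pi_y$ is $\delta$-close to $\Pi_v$ whenever $y$ is in the closed star of a vertex $v$.

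The vertices of $\cK$ are called \emph{colours}. A point of $M$ has colour $v$ if it lies in the closed dual cell of $v$, that is, if its $v$-th barycentric coordinate is maximal. The colours of a point span a simplex of $\cK$. Only the barycentres of $n$-simplices have $n+1$ colours.

By Whitehead's approximation theorem \cite[\S9]{Mun66}, there are a subdivision $\cK'$ of the barycentric subdivision of $\cK$ and a map $\iota':M\to E$, affine on the simplices of $\cK'$, which is as $C^1$-close to $\iota$ as we wish. We perturb it so that vertices have rational images. At each point $y$, the differential of $\iota'$ is piecewise linear, and we may assume that it differs from $d\iota$ by a $\delta$-Lipschitz map. So $\iota'$ is locally injective, and its tangent cone at $y$ is the graph of an $O(\delta)$-Lipschitz map over $\Pi_y$.

\begin{definition}
A \emph{label} is a pair $\ell=(v,P)$ of a colour and a rational $n$-plane. A \emph{labelled cone} $F$ is a finite family of nonempty \emph{parts} $F^\ell$, indexed by labels, such that:
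\begin{itemize}
\item $F^{(v,P)}$ is a finite union of closed convex rational polyhedral cones of dimension $n$ in $P$, and distinct parts meet in dimension less than $n$;
\item the colours of the labels span a simplex of $\cK$;
\item for each of these colours $v$, the union $|F|$ of the parts is the graph of a Lipschitz map $\Pi_v\to\Pi_v^\perp$.
\end{itemize}
It is \emph{$\eta$-flat} if these maps are $\eta$-Lipschitz.
\end{definition}

All our cones will be $O(\delta)$-flat. They are oriented by projection to any of the planes $\Pi_v$.

For $u\in|F|$, the \emph{localization} $F_u$ is the labelled cone formed by the tangent cones at $u$ of the parts containing $u$. The \emph{lineality space} $\lin F$ is the largest subspace whose translations preserve every part. It is rational, and it is the set of $u$ with $F_u=F$. We have $\lin F_u\supset\lin F+\R u$.

\subsection{Weights}
A \emph{weight} is a finitely supported integer-valued function $w$ on labelled cones. For $u\in E$, define a weight $\partial_uw$ by
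\[
(\partial_uw)(G)=\sum_{F:\ u\in|F|,\ F_u=G}w(F).
\]

\begin{definition}
Let $L\subset E$ be a subspace. A weight $w$ is \emph{$L$-null} if:
\begin{itemize}
\item every $F$ in its support has $\lin F\supset L$;
\item $w(F)\ge0$ whenever $\lin F=L$;
\item $\partial_uw=0$ for all $u\notin L$.
\end{itemize}
\end{definition}

The next lemma is a form of the Brianchon--Gram relation. In it the dimension is arbitrary, and labels are just symbols.

\begin{lemma}\label{gram}
Let $N$ be a compact triangulated manifold with labelled top simplices. Suppose given a locally injective map, affine on simplices, from $N$ to $E$ or to a quotient of $E$ by a discrete group of translations. Let $T_\sigma$ be its labelled tangent cone at an interior point of the simplex $\sigma$. Then $w=\sum_\sigma(-1)^{\dim\sigma}[T_\sigma]$ satisfies $\partial_uw=0$ for all $u\ne0$.
\end{lemma}

\begin{proof}
Let $u\in|T_\sigma|$. Moving from an interior point of $\sigma$ in the direction $u$, we enter the interior of a unique simplex $\tau\supset\sigma$, and $(T_\sigma)_u=T_\tau$.

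Now fix a simplex $\tau$ to which $u$ is parallel. Let $u_i$ be the derivatives along $u$ of its barycentric coordinates, and let $I=\{i:u_i\le0\}$. The faces $\sigma$ leading to $\tau$ are those whose vertex set contains $I$. Since $\sum u_i=0$ and $u\ne0$, the set $I$ is nonempty and proper. So the sum of $(-1)^{\dim\sigma}$ over these faces is zero.
\end{proof}

\begin{lemma}\label{complete}
Let $F$ be $\eta$-flat, with $\eta>0$ small, and let $L=\lin F$. There is a finite set $\cS$ of $C\eta$-flat cones, containing $F$ and closed under localization, such that:
\begin{itemize}
\item the cones of $\cS$ use only colours of $F$, and their lineality spaces contain $L$;
\item some $L$-null weight supported in $\cS$ is positive on every $G\in\cS$ with $\lin G=L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P$ be the plane of a label of $F$, and let $A=P\cap L^\perp$, of dimension $j$. If $j=0$, take $\cS=\{F\}$. Otherwise $|F|=L\oplus\operatorname{graph}(h)$, where $h:A\to P^\perp$ is rational, piecewise linear, homogeneous and $O(\eta)$-Lipschitz.

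Choose nearly orthonormal rational bases of $A$ and $P^\perp$, and a rational number $\eta'\in(\eta,2\eta)$. Put $\chi(x)=\eta'\max(0,1-|x|_\infty)$. Replace each coordinate $h_s$ of $h$ by
\[
\max(-\chi,\min(h_s,\chi)).
\]
The new map is $O(\eta)$-Lipschitz, agrees with $h$ near $0$, and vanishes outside $[-1,1]^j$. Colour the cube $[-2,2]^j$ by the projections of the parts of $F$. Extend the map and the colouring periodically under $4\Z^j$.

Triangulate the torus $A/4\Z^j$, with $0$ as a vertex, so that on each top simplex the map is affine and the colour is constant. Label such a simplex by its colour and by the sum of $L$ and the direction of the graph. Apply Lemma \ref{gram} to the graph, and set
\[
\cS=\{L\oplus T_\sigma\},\qquad w=\sum_\sigma(-1)^{\dim\sigma}[L\oplus T_\sigma].
\]
Then $\partial_uw=0$ for $u\notin L$. The vertex $0$ gives the cone $F$. Only vertices can give cones with lineality space equal to $L$, and they are counted positively.
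\end{proof}

Fix an $n$-simplex $\sigma_*$ of $\cK$, with barycentre $b_*$.

\begin{proposition}\label{family}
There is a finite set $\cT$ of $O(\delta)$-flat cones, closed under localization, such that:
\begin{itemize}
\item[(a)] For each $G\in\cT$ with $\lin G\neq0$, some $(\lin G)$-null weight supported in $\cT$ is positive at $G$.
\item[(b)] Exactly one cone $F_*\in\cT$ has all the colours of $\sigma_*$. It is the tangent cone of $\iota'$ at $b_*$, and $\lin F_*=0$.
\item[(c)] There is a $0$-null weight $w_M$ supported in $\cT$ with $w_M(F_*)=1$.
\end{itemize}
\end{proposition}

\begin{proof}
Label each $n$-simplex of $\cK'$ by its colour and the direction of its image under $\iota'$. Let $\cT_0$ be the set of tangent cones of $\iota'$, and let $w_M$ be the weight of Lemma \ref{gram}. Then (b) and (c) hold in $\cT_0$, and the cones of $\cT_0$ with nonzero lineality space have at most $n$ colours.

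For $j=1,\dots,n$, form $\cT_j$ by adding to $\cT_{j-1}$ the sets $\cS$ of Lemma \ref{complete}, for all $F\in\cT_{j-1}$ with $\dim\lin F=j$. The added cones have at most $n$ colours and have lineality of dimension at least $j$. Those with dimension exactly $j$ already satisfy (a), and the others are treated at a later step. So $\cT=\cT_n$ works. The flatness constant has been multiplied by at most $C^n$.
\end{proof}

\section{Hyperbolic pieces modelled on an arrangement}\label{secpieces}

\subsection{The arrangement}
Fix a finite set $\cA$ of rational hyperplanes of $E$, with zero intersection. It divides $E$ into relatively open convex cones, called \emph{cells}. We choose $\cA$ so that every part of every cone of $\cT$ is a union of cells. A \emph{flat} is an intersection of members of $\cA$, including $E$ itself. The \emph{chambers} of a flat are the cells which are open in it.

For $F\in\cT$, the cone $F_u$ depends only on the cell of $u$. Hence $\lin F$ is a flat, and $\lin F_u$ contains the flat spanned by the cell of $u$. The planes of the labels are also flats.

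\begin{lemma}\label{cones}
There is $c_0=c_0(\cA)$ such that, if $A$ and $A'$ are closed cells or flats and $x\in H_A$, then
\[
d(x,H_{A\cap A'})\le d(x,H_{A'})+c_0.
\]
Consequently, for every union $B$ of closed cells, the path metric of $H_B$ is at most $3d+2c_0$.
\end{lemma}

\begin{proof}
Write $x=\sqrt{1+|p|^2}\,o+p$ with $p\in E$. For a closed convex cone $A''$ we have $\sinh d(x,H_{A''})=\dist(p,A'')$. Indeed, let $p'$ be the nearest point to $p$ in $A''$. The half-space $\langle\cdot,p-p'\rangle\le0$ contains $H_{A''}$. Its nearest point to $x$ is proportional to $x-(p-p')$, and so lies in $H_{A''}$.

Since the cones are polyhedral, there is $\kappa\ge1$ with $\dist(p,A\cap A')\le\kappa\dist(p,A')$ for all $p\in A$. Take $c_0=\log\kappa$. For the last claim, join $x\in H_A$ to $x'\in H_{A'}$ through the point of $H_{A\cap A'}$ nearest to $x$.
\end{proof}

Let $Y$ be a proper geodesic space. We say that $D:Y\to\H^m$ is \emph{$\rho$-conical} if each closed $\rho$-ball of $Y$ lies in an open set which $D$ maps, by a length-preserving homeomorphism, onto the intersection of an open ball with an isometric copy of some $H_B$, where $B$ is a union of closed cells.

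\begin{lemma}\label{global}
There is $\lambda=\lambda(\cA)\ge1$ with the following property. If $D$ is $\rho$-conical with $\rho\ge\lambda$, then $D$ is injective and
\[
d_Y(y,y')\le\lambda\, d(Dy,Dy')+\lambda.
\]
Moreover, geodesics with endpoints in $D(Y)$ or its limit set lie within distance $\lambda$ of $D(Y)$.
\end{lemma}

\begin{proof}
A geodesic of $Y$ of length at most $\rho$ is mapped to a shortest path in the corresponding copy of $H_B$. By Lemma \ref{cones}, geodesics of $Y$ are thus mapped to $\rho$-local $(3,2c_0)$-quasigeodesics. For large $\rho$ these are uniform quasigeodesics, and they stay uniformly close to geodesics \cite[Chapter 3]{CDP90}. Finally, two points with the same image are $\lambda$-close, hence equal.
\end{proof}

\subsection{A cover in standard position}
A set $\cQ$ of flats is \emph{closed} if it contains all the subflats of its members. Suppose that finite-index subgroups $\Lambda_P\subset\Gamma_P$ are chosen for $P\in\cQ$, with $\Lambda_Q\subset\Lambda_P$ whenever $Q\subset P$. The choice is \emph{$R$-standard} if for all $P\in\cQ$ and $x\in H_P$ there is $\gamma\in\Lambda_P$ such that, for all flats $Q\subset P$ and all $g\in\Lambda_P$,
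\begin{equation}\label{standard}
gH_Q\cap B(x,R)\ne\emptyset\quad\Longrightarrow\quad g\in\gamma\Lambda_Q .
\end{equation}

In that case put $X_P=\Lambda_P\backslash H_P$. By \eqref{standard}, $X_Q$ embeds in $X_P$ for $Q\subset P$, and $X_Q\cap X_{Q'}=X_{Q\cap Q'}$ inside $X_P$. Gluing the $X_P$ along these embeddings gives a compact connected space $X_\cQ$, with base point $X_0=\{o\}$. The inclusions $H_P\subset\H^m$ define a developing map $D:\widetilde X_\cQ\to\H^m$. Its holonomy restricts to the inclusion on each $\Lambda_P$.

Let $y\in X_\cQ$, let $Q$ be the smallest flat with $y\in X_Q$, and lift $y$ to $\tilde y\in H_Q$. A ball of radius $s$ in $\widetilde X_\cQ$ about a lift of $y$ is \emph{central} if the following holds whenever $Q\subset P\in\cQ$: a translate $gH_{Q'}$, with $Q'\subset P$ and $g\in\Lambda_P$, meets $B(\tilde y,s)$ only when $Q'\supset Q$ and $g\in\Lambda_{Q'}$. Up to a deck transformation, $D$ maps a central ball homeomorphically onto
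\[
B(\tilde y,s)\cap\bigcup_{Q\subset P\in\cQ}H_P .
\]

\begin{lemma}\label{central}
For every $\rho$ there is $R=R(\rho,\cA)$ such that, for an $R$-standard choice, every closed $\rho$-ball of $\widetilde X_\cQ$ lies in a central ball. In particular $D$ is $\rho$-conical.
\end{lemma}

\begin{proof}
Start with the concentric ball of radius $s=\rho+1$. When we apply \eqref{standard} at $\tilde y\in H_Q$, we get $\gamma\in\Lambda_Q$. So if the ball is not central, some $\gamma H_{Q'}$ with $Q'\not\supset Q$ meets $B(\tilde y,s)$. By Lemma \ref{cones}, there is a point of $\gamma H_{Q\cap Q'}\subset H_Q$ within distance $s+c_0$ of $\tilde y$. Move the centre to this point and replace $s$ by $2s+c_0$. The dimension of $Q$ has decreased, so the process stops after at most $m$ steps. Take $R$ larger than all the radii that can occur.
\end{proof}

\begin{proposition}\label{exists}
For every $R$ there is an $R$-standard choice on the set of all flats.
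\end{proposition}

\begin{proof}
Put $R_m=R$. Going downwards, choose $R_{j-1}\ge R_j$ so large that Lemma \ref{central} applies with $\rho=2\lambda R_j+\lambda$. We construct an $R_j$-standard choice on the flats of dimension at most $j$, by induction on $j$, starting from $\Lambda_0=\{1\}$.

Let $\dim P=j$, and let $\cQ$ be the set of proper subflats of $P$. By Lemmas \ref{global} and \ref{central}, the developing map of $X_\cQ$ is an injective quasi-isometric embedding into $H_P$. So the holonomy identifies $\pi_1X_\cQ$ with a convex-cocompact subgroup $\Lambda\subset\Gamma_P$. The points of $\widetilde X_\cQ$ sent into a given ball of radius $R_j$ are pairwise $\rho$-close, so they lie in one central ball. Hence \eqref{standard} holds with radius $R_j$, for $Q\in\cQ$, with $\Lambda$ in place of $\Lambda_P$.

The elements $g\in\Gamma_P$ with $d(gH_Q,H_{Q'})\le2R_j$ for some $Q,Q'\in\cQ$ form finitely many double cosets $\Lambda_{Q'}g\Lambda_Q$. By Theorem \ref{sep}, some finite-index subgroup $\Lambda_P\subset\Gamma_P$ contains $\Lambda$ and avoids those double cosets which are not in $\Lambda$. If $g,g'\in\Lambda_P$ and both $gH_Q$ and $g'H_{Q'}$ meet $B(x,R_j)$, then $g\in g'\Lambda$. So \eqref{standard} for $\Lambda_P$ follows from \eqref{standard} for $\Lambda$, applied at $g'^{-1}x$.
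\end{proof}

From now on $\rho=10\lambda$, and we fix an $R$-standard choice on all flats, with $R$ given by Lemma \ref{central}. Then $X_E$ is a finite cover of $X$, and it contains all the $X_P$.

\subsection{The pieces}
Let $X_P^\circ$ be the complement in $X_P$ of the $X_Q$ with $Q\subsetneq P$. A \emph{chart} at $x\in X_Q^\circ$ is given by a lift of $x$ to $H_Q$. Near that lift, $X_P$ corresponds to $H_P$ for each $P\supset Q$. Two charts differ by an element of $\Lambda_Q$.

The \emph{piece} $W_P$ is the completion of $X_P^\circ$ for its path metric. It is a compact manifold with boundary, possibly disconnected. A point of $\partial W_P$ is a pair $(x,c)$, where $x\in X_Q^\circ$ for some $Q\subsetneq P$, and $c$ is a \emph{local chamber} of $X_P$ at $x$. The local chambers are the components of $P$ minus those hyperplanes of $\cA$ which contain $Q$ but not $P$. They are invariant under translation by $Q$, so this description does not depend on the chart. The points of $\partial W_P$ over $o$ correspond to the chambers of $P$.

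\begin{lemma}\label{pieces}
Let $P\neq0$, and let $W$ be a component of $W_P$.
\begin{itemize}
\item[(a)] Every component of $\partial W$ contains a point over $o$.
\item[(b)] $\pi_1W$ is a convex-cocompact subgroup of $\Gamma$. The fundamental groups of the components of $\partial W$ inject into it, and form a malnormal family of quasiconvex subgroups.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $(x,c)\in\partial W$, with $x\in X_Q^\circ$ and $Q\neq0$. Move $x$ along a path to $o$ in $X_Q$, carrying $c$ along, until it first reaches a smaller stratum. Then repeat.

(b) The universal cover of $W$ is the closure $\Omega$ of a component of $H_P$ minus a locally finite family of hyperplanes. It is convex, and $\pi_1W$ acts on it cocompactly.

In a central ball of $H_P$, the set $\partial\Omega$ is either empty or the boundary of a convex cone with apex at the centre. In the second case it is star-shaped, and it is modelled on a union of closed cells. Hence the universal cover of each component of $\partial W$ maps $\rho$-conically to $\H^m$. Lemma \ref{global} gives injectivity and quasiconvexity.

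The same description shows that distinct components of $\partial\Omega$ are at distance at least $\rho$. If a nontrivial element preserved two of them, its axis would lie within distance $\lambda$ of both. This is impossible, since $\rho>2\lambda$.
\end{proof}

\subsection{Stable filling}
Recall that subgroups $A_1,\dots,A_s$ of a group form a \emph{malnormal family} if $A_i\cap gA_jg^{-1}\ne\{1\}$ implies $i=j$ and $g\in A_i$.

\begin{theorem}[Wilton--Zalesskii {\cite[Corollary 3.4]{WZ17}}]\label{WZ}
Let $\pi$ be a torsion-free word-hyperbolic group which is virtually the fundamental group of a compact special cube complex. The closures in the profinite completion $\widehat\pi$ of a finite malnormal family of quasiconvex subgroups form a malnormal family.
\end{theorem}

Coverings are allowed to be disconnected or empty, and $aS$ denotes $a$ disjoint copies of $S$.

\begin{proposition}\label{filling}
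Let $S\to\partial W_P$ be a finite covering whose degree is constant on the boundary of each component of $W_P$. There are an integer $a\ge1$ and finite coverings $W'$, $W''$ of $W_P$ such that
\[
\partial W''\cong aS\sqcup\partial W'
\]
as coverings of $\partial W_P$.
\end{proposition}

\begin{proof}
It suffices to treat one component $W$ of $W_P$. Let $\pi=\pi_1W$, and let $A_1,\dots,A_s$ be its boundary subgroups. The covering $S$ corresponds to finite $A_i$-sets $S_i$, all of the same cardinality $t$. We want finite $\pi$-sets $U'$ and $U''$ with $U''\cong aS_i\sqcup U'$ as $A_i$-sets, for every $i$.

By Theorem \ref{sep}, there is an open normal subgroup $N\subset\widehat\pi$ such that $N\cap A_i$ acts trivially on $S_i$ for all $i$. So the action on $S_i$ extends to $\overline A_iN$, with $N$ acting trivially.

Consider the elements $h^{-1}gh'g^{-1}$, where $h\in\overline A_i\setminus N$, $h'\in\overline A_j$, $g\in\widehat\pi$, and either $i\ne j$ or $g\notin\overline A_iN$. They form a compact set. By Lemma \ref{pieces} and Theorems \ref{sep} and \ref{WZ}, this set does not contain $1$. Choose an open normal subgroup $N'\subset N$ disjoint from it. Let $\mathsf G=\widehat\pi/N'$, and let $\mathsf A_i$ and $\mathsf N$ be the images of $A_i$ and $N$. Then
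\begin{equation}\label{fusion}
\mathsf A_i\cap g\mathsf A_jg^{-1}\subset\mathsf N\qquad\text{unless $i=j$ and $g\in\mathsf A_i\mathsf N$.}
\end{equation}

Define a function $\mu$ on conjugacy classes of subgroups of $\mathsf G$ as follows. If $\mathsf B\subset\mathsf A_i$, then $\mu(\mathsf B)$ is the number of fixed points of $\mathsf B$ in $S_i$. On the remaining classes, $\mu=0$. To see that this is well defined, suppose that $\mathsf B\subset\mathsf A_i$ and $g^{-1}\mathsf Bg\subset\mathsf A_j$. By \eqref{fusion} there are two cases. Either $\mathsf B\subset\mathsf N$, and both counts equal $t$. Or $i=j$ and $g$ acts on $S_i$, and the counts again agree.

For a finite group, the matrix counting the fixed points of subgroups on transitive sets is triangular with nonzero diagonal. This is Burnside's table of marks. Hence a finite $\mathsf G$-set is determined by its fixed-point counts, and these counts span all rational functions on conjugacy classes of subgroups. So there are $a\ge1$ and finite $\mathsf G$-sets $U'$, $U''$ with
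\[
|U''^{\,\mathsf B}|-|U'^{\,\mathsf B}|=a\mu(\mathsf B)\qquad\text{for all }\mathsf B\subset\mathsf G.
\]
The $\mathsf A_i$-sets $U''$ and $aS_i\sqcup U'$ then have the same fixed-point counts, so they are isomorphic.
\end{proof}

\section{Solving the gluing problem}\label{secglue}

\subsection{Polyhedral manifolds}
Let $x\in X_Q^\circ$, and let $F\in\cT$ satisfy $\lin F\supset Q$. The \emph{sheet of type $F$} at $x$ is the germ of $H_F:=H_{|F|}$ in a chart at $x$. It does not depend on the chart, since $\Lambda_Q$ preserves each $H_{F^\ell}$. The point of the sheet which corresponds to $u\in|F|$ in the Klein model is given the \emph{type} $F_u$. Near that point, the sheet coincides with the sheet of type $F_u$.

If $c$ is a local chamber at $x$, then $c$ is either contained in $|F|$ or disjoint from it. In the first case $F_u$ is the same for all $u\in c$, and we denote it by $F_c$. Indeed, $F$ is its own localization at a point of a chamber of $Q$. So its parts are unions of cells of the arrangement formed by the hyperplanes of $\cA$ containing $Q$.

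\begin{definition}
Let $\cQ$ be a closed set of flats. A \emph{$\cQ$-complex} is a compact Hausdorff space $Z$ with a continuous map $\varphi:Z\to X_\cQ$ and a type function $\tau:Z\to\cT$, subject to the following condition. Each $z\in Z$ has a neighbourhood which $\varphi$ maps homeomorphically, preserving types, onto a neighbourhood of $\varphi(z)$ in the intersection of $X_\cQ$ with the sheet of type $\tau(z)$.

When $\cQ$ is the set of all flats, $Z$ is called a \emph{polyhedral manifold}. The weight $w_Z$ of a complex counts the points of each type in $\varphi^{-1}(o)$.
\end{definition}

A polyhedral manifold is a closed oriented topological $n$-manifold. Its part over $X_\cQ$ is a $\cQ$-complex. Its pull-back by a finite covering of $X_E$ is again a polyhedral manifold. Its points of type $G$ over $X_P^\circ$ form a finite covering of $X_P^\circ$. We call the corresponding covering of $W_P$ its \emph{$G$-stratum}.

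\subsection{Attaching one piece}
Let $Z$ be a $\cQ$-complex, and let $P\notin\cQ$ be a flat whose proper subflats lie in $\cQ$. For $G\in\cT$, put
\[
S_G(Z)=\{((x,c),z)\in\partial W_P\times Z:\ \varphi(z)=x,\ c\subset|\tau(z)|,\ \tau(z)_c=G\}.
\]
The conditions on $c$ and $\tau(z)$ are locally constant as $(x,c)$ moves in $\partial W_P$ and $z$ follows in its sheet. So $S_G(Z)$ is a finite covering of $\partial W_P$. If $Z$ is part of a polyhedral manifold, then $S_G(Z)$ is the boundary of the $G$-stratum of that manifold.

The fibre of $S_G(Z)$ over $(o,c)$ has $(\partial_uw_Z)(G)$ elements, for any $u\in c$. We say that a weight $w$ is \emph{balanced along $P$} if $\partial_uw=\partial_{u'}w$ whenever $u$ and $u'$ lie in chambers of $P$ that belong to the same component of $W_P$. These are the gluing equations. We note three facts.
\begin{itemize}
\item If $w_Z$ is balanced along $P$, then Proposition \ref{filling} applies to every $S_G(Z)$, by Lemma \ref{pieces}(a).
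\item The weight of a polyhedral manifold is balanced along every flat.
\item If $L$ is a flat, an $L$-null weight is balanced along every flat $P\not\subset L$, because the chambers of $P$ are disjoint from $L$.
\end{itemize}

\begin{lemma}\label{attach}
Suppose that each $S_G(Z)$ is the boundary of a finite covering of $W_P$. Then $Z$ extends to a $(\cQ\cup\{P\})$-complex.
\end{lemma}

\begin{proof}
Attach these coverings to $Z$ by the projections $S_G(Z)\to Z$, and give type $G$ to the interior of the one bounded by $S_G(Z)$. Let $z\in Z$. Each local chamber $c$ of $X_P$ at $\varphi(z)$ with $c\subset|\tau(z)|$ determines exactly one point of $\bigsqcup_GS_G(Z)$ over $z$. So exactly one copy of $c$ is attached at $z$, and it has type $\tau(z)_c$. Nothing else is attached at $z$. This is the required local model.
\end{proof}

\subsection{Realizing null weights}

\begin{theorem}\label{realize}
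Let $L$ be a flat, and let $w$ be an $L$-null weight supported in $\cT$. There are an integer $a\ge1$ and a polyhedral manifold $Z$ such that:
\begin{itemize}
\item[(i)] the lineality space of every type in $Z$ contains $L$;
\item[(ii)] if $\lin F=L$, then $w_Z(F)=a\,w(F)$, and $Z$ contains $a\,w(F)$ copies of $X_L$ of constant type $F$.
\end{itemize}
\end{theorem}

\begin{proof}
We argue by descending induction on $\dim L$. Let $\cT'$ be the set of $G\in\cT$ with $\lin G\supsetneq L$. It is empty if $\dim L\ge n$. For $G\in\cT'$, Proposition \ref{family}(a) and the induction hypothesis give a polyhedral manifold $Z_G$. All its types are in $\cT'$, and it contains a copy of $X_{\lin G}$ of type $G$. In particular $w_{Z_G}(G)>0$.

The negative values of $w$ occur only on $\cT'$. So, for a large integer $p$, the weight
\[
w^+=w+p\sum_{G\in\cT'}w_{Z_G}
\]
is nonnegative. It agrees with $w$ outside $\cT'$, and it is balanced along every flat not contained in $L$.

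Let $\cQ$ be the set of subflats of $L$. Let $Z$ be the disjoint union, over all $F$, of $w^+(F)$ copies of $X_L$ of constant type $F$. This is a $\cQ$-complex. It satisfies (i) and (ii), and also:
\begin{itemize}
\item[(iii)] $w_Z$ is balanced along every flat not contained in $L$.
\end{itemize}
We now add the other flats to $\cQ$ one at a time, in order of increasing dimension. At each step we preserve (i), (ii) and (iii), allowing $a$ to change.

Let $P$ be the next flat. If $S_G(Z)$ is nonempty, then $\lin G\supset L+P$, so $G\in\cT'$. By (iii) and Proposition \ref{filling}, there are an integer $a'\ge1$ and finite coverings $W'_G$, $W''_G$ of $W_P$ with
\[
\partial W''_G\cong a'S_G(Z)\sqcup\partial W'_G .
\]
We can take the same $a'$ for all $G$, and we take $W'_G$ and $W''_G$ empty when $S_G(Z)$ is empty.

Let $V$ be a component of $W'_G$, covering a component $W$ of $W_P$. The group $\pi_1V$ is convex-cocompact and has finite index in $\pi_1W$. By Theorem \ref{sep}, some finite-index subgroup of $\Lambda_E$ meets $\pi_1W$ exactly in $\pi_1V$. Pull $Z_G$ back by the corresponding covering of $X_E$. Since $Z_G$ contains a copy of $X_P$ of type $G$, the $G$-stratum of the pull-back has $V$ as a component.

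Let $Z^*$ be the disjoint union of these pull-backs, over all $G$ and $V$. It is a polyhedral manifold with all its types in $\cT'$. For every $G$, its $G$-stratum over $W_P$ has the form $W'_G\sqcup W^*_G$. Let $Z'$ be the disjoint union of $a'Z$ and the part of $Z^*$ over $X_\cQ$. Then
\[
S_G(Z')\cong a'S_G(Z)\sqcup\partial W'_G\sqcup\partial W^*_G\cong\partial(W''_G\sqcup W^*_G).
\]
By Lemma \ref{attach}, $Z'$ extends to a $(\cQ\cup\{P\})$-complex. Its weight is $a'w_Z+w_{Z^*}$, and the copies of $X_L$ have not been altered. So (i), (ii) and (iii) still hold. When all flats have been added, we have a polyhedral manifold.
\end{proof}

\section{From polyhedral to minimal submanifolds}\label{secmin}

In this section $Z$ is a connected polyhedral manifold, with the path metric induced by $\varphi$. The constants in $O(\delta)$ still depend only on $m$, and not on $\cA$.

\subsection{Flatness at unit scale}

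\begin{lemma}\label{graph}
The lift $\tilde\varphi:\widetilde Z\to\H^m$ is an embedding with closed image $\Sigma$. Let $z\in\Sigma$. In the ball of radius $1/2$ of the Klein model centred at $z$, the set $\Sigma$ is the graph of an $O(\delta)$-Lipschitz map over the plane of any $n$-dimensional face through $z$.
\end{lemma}

\begin{proof}
Consider a central ball in $\widetilde X_E=\H^m$. Its radial contraction preserves the strata, so it lifts to the pull-back of $Z$. Hence each component of the preimage of the ball is mapped homeomorphically onto the intersection of the ball with a translate of some $H_F$. So $\tilde\varphi$ is $\rho$-conical. By Lemma \ref{global} it is a proper embedding, and points of $\Sigma$ at distance at most $1$ in $\H^m$ are $2\lambda$-close in $\widetilde Z$. After applying an element of $\Lambda_E$, we may thus assume that $\Sigma$ coincides with $H_F$ in $B(z,1)$.

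Write $z=\cosh r\,o+\sinh r\,u$, where $u$ is a unit vector in a part of $F$ with plane $P$. Then $|F|$ is the graph of a homogeneous $\eta$-Lipschitz map $h:P\to P^\perp$, with $\eta=O(\delta)$ and $h(u)=0$. Put $z'=\sinh r\,o+\cosh r\,u$. Klein coordinates at $z$ are given by
\[
(t,p,y)\in\R\times(P\cap u^\perp)\times P^\perp\ \longmapsto\ \R\,(z+tz'+p+y).
\]
In these coordinates, $H_F$ has the equation
\[
y=h(su+p),\qquad s=\sinh r+t\cosh r .
\]
The derivative in $p$ is at most $\eta$. The derivative in $t$ is $\cosh r\cdot dh(u)$, which is at most $2\eta$ if $r\le1$.

Suppose that $r\ge1$ and $|t|,|p|\le1/2$. Then $s\ge(\cosh r)/4$. At the point $su+p$, homogeneity gives $s\,dh(u)=h(su+p)-dh(p)$. Since $h(su)=0$, the right side has norm at most $2\eta|p|$. So the derivative in $t$ is at most $4\eta$.
\end{proof}

\subsection{Smoothing and solving the minimal submanifold equation}

\begin{proposition}\label{minimal}
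There are a smooth structure on $Z$ and a minimal immersion $\psi:Z\to X_E$ with $|\II|=O(\delta)$. The map $\psi$ is $O(\delta)$-close to $\varphi$, and its tangent plane at $z$ is $O(\delta)$-close to the planes of the faces through $z$.
\end{proposition}

\begin{proof}
We first smooth $\Sigma$ by averaging projections, as is usual for sets that are nearly flat at a given scale (compare \cite{FIK20}). For $z\in\Sigma$, choose equivariantly a face through $z$. Let $\pr_z$ be the orthogonal projection of $\R^{m,1}$ onto the normal space of that face. If $d(z,z')\le1/5$, the two chosen planes are $O(\delta)$-close to $\Sigma$, and to each other, in $B(z',1/10)$. So $\pr_{z'}=\pr_z+O(\delta)$ in a Lorentz frame based at $z$.

Choose a maximal $\pi_1Z$-invariant $\frac1{200}$-separated set $\{z_i\}$ in $\Sigma$. On the $\frac1{100}$-neighbourhood of $\Sigma$, choose an equivariant smooth partition of unity $(\theta_i)$, subordinate to the balls $B(z_i,\frac1{20})$, with $C^5$ bounds depending only on $m$. Put
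\[
A(x)=\sum_i\theta_i(x)\pr_{z_i}.
\]
On $B(z,\frac1{100})$ we have $A=\pr_z+O(\delta)$ in $C^5$. Let $p(x)$ be the spectral projection of $A(x)$ for the eigenvalues near $1$, and set
\[
\Sigma_1=\{x:\ p(x)A(x)x=0\}.
\]
On $B(z,\frac1{100})$ this equation is equivalent to $\pr_zp(x)A(x)x=0$, whose left side is $\pr_zx+O(\delta)$ in $C^5$. By the implicit function theorem, $\Sigma_1$ is a smooth invariant submanifold. Near $z$ it is a graph of $C^5$ norm $O(\delta)$ over the chosen plane. By Lemma \ref{graph}, each small normal disc of $\Sigma_1$ meets $\Sigma$ exactly once. So the nearest-point projection identifies $Z$ with $\Sigma_1/\pi_1Z$.

Now let $V$ be a small normal vector field on this closed manifold. The mean curvature of its normal graph, transported and projected back to the normal bundle, is
\[
H_0-JV+\mathcal R(V),\qquad J=\nabla^*\nabla+n+O(\delta^2).
\]
Here $\|H_0\|_{C^{1/2}}=O(\delta)$, the operator $J$ is the Jacobi operator, and the term $O(\delta^2)$ has order zero. The remainder satisfies $\mathcal R(0)=0$ and
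\[
\|\mathcal R(V)-\mathcal R(V')\|_{C^{1/2}}\le C\big(\|V\|_{C^{2,1/2}}+\|V'\|_{C^{2,1/2}}\big)\|V-V'\|_{C^{2,1/2}} .
\]
At a maximum of $|V|$ we have $\langle\nabla^*\nabla V,V\rangle\ge0$. Since $n\ge2$, this gives $\|V\|_\infty\le\|JV\|_\infty$. So the self-adjoint elliptic operator $J$ is invertible. Schauder estimates in the above charts bound $J^{-1}:C^{1/2}\to C^{2,1/2}$ by a constant depending only on $m$.

For small $\delta$, the map $V\mapsto J^{-1}(H_0+\mathcal R(V))$ is therefore a contraction of a ball of radius $O(\delta)$ in $C^{2,1/2}$. The graph of its fixed point is minimal, hence smooth, and has the stated properties.
\end{proof}

\subsection{The almost-fuchsian condition}
The following is classical for surfaces \cite{Uhl83,Eps86}. We recall the proof.

\begin{lemma}\label{AF}
Let $\psi:M'\to X$ be an $\eps$-almost-fuchsian immersion of a closed connected manifold. The normal exponential map of $\widetilde M'$ is a diffeomorphism onto $\H^m$. For $x,y\in\widetilde M'$,
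\begin{equation}\label{distortion}
d(\tilde\psi(x),\tilde\psi(y))\ge\sqrt{1-\eps^2}\;d_{\widetilde M'}(x,y).
\end{equation}
Hence $\psi$ is injective on $\pi_1$, with convex-cocompact image.
\end{lemma}

\begin{proof}
Let $\nu$ be a unit normal vector with shape operator $B_\nu$. At $r\nu$, the differential of the normal exponential map sends horizontal and vertical vectors to orthogonal subspaces. It does not contract vertical vectors. On horizontal vectors it is $\cosh r-\sinh r\,B_\nu$, whose eigenvalues are at least $\sqrt{1-\eps^2}$. So the pulled-back metric is complete. The map is then a covering of $\H^m$, hence a diffeomorphism.

A geodesic of $\widetilde M'$ has curvature at most $\eps$ in $\H^m$. The distance $r$ to its initial point satisfies $r'(0)=1$ and $r''\ge(1-r'^2)-\eps\sqrt{1-r'^2}$. So $r'\ge\sqrt{1-\eps^2}$ at all times, which gives \eqref{distortion}.
\end{proof}

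\section{Proof of the main theorem}\label{secproof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: reduction to an immersion.}
By Serre's finiteness theorem, the stable Hurewicz map of the Thom space of $\xi$ is a rational isomorphism. By the Thom isomorphism and the Pontryagin--Thom construction, there are a closed oriented $n$-manifold $M_1$ and a map $f_1:M_1\to M$ of positive degree such that $TM_1\oplus f_1^*\xi$ is stably trivial. We may assume that $M_1$ is connected, by keeping a component of positive degree.

This bundle has rank $m>n$, so it is trivial. By Hirsch's theorem \cite{Hir59}, $M_1$ immerses in $E$ with normal bundle $f_1^*\xi$. We may replace $(M,\xi)$ by $(M_1,f_1^*\xi)$. So we assume that we have an immersion $\iota:M\to E$ with $\xi_y=\Pi_y^\perp$.

\emph{Step 2: the immersion $\psi$.}
Run the constructions of Sections \ref{seccones} to \ref{secmin}, with $\delta$ small in terms of $\eps$ and $m$. Theorem \ref{realize}, applied to $L=0$ and $w=w_M$, gives a polyhedral manifold with a point of type $F_*$. Let $Z$ be a component containing such a point. Since $\lin F_*=0$, all the points of type $F_*$ lie over $o$. Let $a\ge1$ be their number in $Z$.

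Let $M'=Z$, and let $\psi$ be the immersion of Proposition \ref{minimal}, followed by the covering $X_E\to X$. Then (a) holds.

\emph{Step 3: the map $f$.}
Let $Z_v$ be the closed set of points of $Z$ whose type has the colour $v$. Whenever some of the $Z_v$ have a common point, their colours span a simplex of $\cK$. Choose small open neighbourhoods $O_v\supset Z_v$ with the same property, and a partition of unity $(\theta_v)$ subordinate to them. Define
\[
f=\sum_v\theta_v\,v:\ Z\longrightarrow|\cK|=M.
\]

By Proposition \ref{family}(b), the only points with all the colours of $\sigma_*$ are the $a$ points of type $F_*$. Around each of them, choose a small closed ball and a homeomorphism $\kappa$ from it onto a neighbourhood of $b_*$ in $\sigma_*$, preserving colours and orientation. This is possible because both are modelled on $F_*$. If the $O_v$ are small enough, then $f^{-1}(b_*)$ lies in the interiors of these balls, and $f$ maps the balls into $\sigma_*$.

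Let $z$ be on the boundary of one of the balls, and let $v$ be a vertex of $\sigma_*$ at which the barycentric coordinates of $\kappa(z)$ are smallest. That coordinate is less than $1/(n+1)$, and $z\notin Z_v$. By compactness, we have $\theta_v(z)=0$ for all such pairs $(z,v)$ if the $O_v$ are small enough. So, on the boundary sphere, the straight-line homotopy from $\kappa$ to $f$ avoids $b_*$. Each ball therefore contributes $+1$ to the degree, and $\deg f=a>0$.

\emph{Step 4: the normal bundle.}
Let $z\in Z$ lie over $X_Q^\circ$. A chart identifies $Q^\perp\subset E$ with the normal space of $X_Q$ at $\varphi(z)$. This identification does not depend on the chart, since $\Lambda_Q$ fixes $Q^\perp$. For each label $\ell=(v,P)$ of the type of $z$, let
\[
\beta_\ell(z):\ \xi_{f(z)}\longrightarrow P^\perp\subset Q^\perp\subset T_{\varphi(z)}X_E
\]
be the orthogonal projection in $E$. It is continuous on the closed set of points having the label $\ell$.

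The point $f(z)$ lies in the closed star of $v$, so $\xi_{f(z)}$ is $O(\delta)$-close to $P^\perp$. Hence the maps $\beta_\ell(z)$, for the various labels at $z$, are all $O(\delta)$-close to the inclusion $\xi_{f(z)}\subset E$, and so to each other.

Extend each $\beta_\ell$ continuously to a small neighbourhood of its domain, and average with a partition of unity. We obtain a bundle map $f^*\xi\to\varphi^*TX_E$. At each point $z$, it is $O(\delta)$-close to an isometry onto the normal space of a face through $z$. Compose it with parallel transport from $\varphi(z)$ to $\psi(z)$, and then with the projection to the normal space of $\psi$. By Proposition \ref{minimal}, the result is an isomorphism. This proves (b).

\emph{Step 5: the covers.}
Property (c) follows from (a), (b) and Lemma \ref{AF}. In particular, the compact manifold $M'$ embeds in the cover of $X$ associated with $\psi_*\pi_1M'$. This subgroup is separable by Theorem \ref{sep}, so $M'$ embeds in an intermediate finite cover. This proves (d).
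\end{proof}

\begin{proof}[Proof of Corollaries \ref{coreuler}, \ref{cordisc} and \ref{corbord}]
For Corollary \ref{coreuler}, take $M=S^n$ and $\xi=TS^n$. The Euler number of $f^*\xi$ is $2\deg f$.

The bundle $TX\oplus\R$ is flat, so its rational Pontryagin classes vanish. By (b), the total rational Pontryagin classes satisfy
\begin{equation}\label{pont}
p(TM')=f^*p(\xi)^{-1}.
\end{equation}
For Corollary \ref{cordisc}, take $M=\mathbb{CP}^{n/2}$ and $\xi=\mathcal O(1)$. Then $e^{n/2}[M']=\deg f$. For $n=4$, \eqref{pont} gives $p_1(TM')=-e^2$, so $M'$ has signature $-(\deg f)/3$.

For Corollary \ref{corbord}, represent a given cobordism class by a connected manifold $M$. By Whitney's theorem, $M$ immerses in $\R^m$. Let $\xi$ be the normal bundle. By \eqref{pont}, the Pontryagin numbers of $M'$ are $\deg f$ times those of $M$. So $[M']=(\deg f)[M]$ in rational cobordism.

Finally, an $\eps$-almost-fuchsian manifold $M'$ has curvature in $[-1-2\eps^2,-1+\eps^2]$. By \eqref{distortion}, its limit set is homeomorphic to the ideal boundary of $\widetilde M'$, which is an $(n-1)$-sphere. The volume entropy of $M'$ is at most $(n-1)\sqrt{1+2\eps^2}$. By \eqref{distortion} again, the critical exponent of $\psi_*\pi_1M'$ is at most this number divided by $\sqrt{1-\eps^2}$. For a convex-cocompact group, the critical exponent is the Hausdorff dimension of the limit set \cite{Sul79}.
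\end{proof}

\begin{thebibliography}{BHW11}

\bibitem[Ago13]{Ago13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[Bel98]{Bel98} I. Belegradek, \emph{Intersections in hyperbolic manifolds}, Geom. Topol. 2 (1998), 117--144.

\bibitem[BHW11]{BHW11} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011), 431--448.

\bibitem[Bro23]{Bro23} S. Bronstein, \emph{Almost-fuchsian structures on disk bundles over a surface}, arXiv:2305.06665.

\bibitem[Bro24]{Bro24} S. Bronstein, \emph{Almost-Fuchsian representations in $\mathrm{PU}(2,1)$}, arXiv:2411.16261.

\bibitem[BRR26]{BRR26} M. Bustamante, E. Reyes and S. Riolo, \emph{Stably tangential strict hyperbolization}, arXiv:2604.05956.

\bibitem[CD95]{CD95} R. Charney and M. Davis, \emph{Strict hyperbolization}, Topology 34 (1995), 329--350.

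\bibitem[CDP90]{CDP90} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[Eps86]{Eps86} C. Epstein, \emph{The hyperbolic Gauss map and quasiconformal reflections}, J. Reine Angew. Math. 372 (1986), 96--135.

\bibitem[FIK+20]{FIK20} C. Fefferman, S. Ivanov, Y. Kurylev, M. Lassas and H. Narayanan, \emph{Reconstruction and interpolation of manifolds. I}, Found. Comput. Math. 20 (2020), 1035--1133.

\bibitem[Gai08]{Gai08} A. Gaifullin, \emph{The construction of combinatorial manifolds with prescribed sets of links of vertices}, Izv. Math. 72 (2008), 845--899.

\bibitem[GLT88]{GLT88} M. Gromov, H. B. Lawson and W. Thurston, \emph{Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IH\'ES 68 (1988), 27--45.

\bibitem[Hag08]{Hag08} F. Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata 135 (2008), 167--209.

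\bibitem[Hir59]{Hir59} M. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959), 242--276.

\bibitem[HJ26]{HJ26} X. H. Han and R. Jiang, \emph{Asymptotically geodesic hypersurfaces and the fundamental groups of hyperbolic manifolds}, arXiv:2603.24869.

\bibitem[HW12]{HW12} F. Haglund and D. Wise, \emph{A combination theorem for special cube complexes}, Ann. of Math. 176 (2012), 1427--1482.

\bibitem[Kap07]{Kap07} M. Kapovich, \emph{Kleinian groups in higher dimensions}, arXiv:math/0701370.

\bibitem[KM12]{KM12} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012), 1127--1190.

\bibitem[Kui88]{Kui88} N. Kuiper, \emph{Hyperbolic 4-manifolds and tesselations}, Publ. Math. IH\'ES 68 (1988), 47--76.

\bibitem[LR22]{LR22} J.-F. Lafont and L. Ruffoni, \emph{Special cubulation of strict hyperbolization}, arXiv:2206.03620.

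\bibitem[MRS20]{MRS20} B. Martelli, S. Riolo and L. Slavich, \emph{Compact hyperbolic manifolds without spin structures}, Geom. Topol. 24 (2020), 2647--2674.

\bibitem[Mun66]{Mun66} J. Munkres, \emph{Elementary differential topology}, Ann. of Math. Studies 54, Princeton Univ. Press, 1966.

\bibitem[Ont20]{Ont20} P. Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math. IH\'ES 131 (2020), 1--72.

\bibitem[Sul79]{Sul79} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979), 171--202.

\bibitem[Uhl83]{Uhl83} K. Uhlenbeck, \emph{Closed minimal surfaces in hyperbolic 3-manifolds}, Seminar on minimal submanifolds, Ann. of Math. Studies 103 (1983), 147--168.

\bibitem[WZ17]{WZ17} H. Wilton and P. Zalesskii, \emph{Distinguishing geometries using finite quotients}, Geom. Topol. 21 (2017), 345--384; arXiv:1411.5212.

\end{thebibliography}
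\end{document}
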